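\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\bP}{\mathbf P}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand\qbi[3]{\genfrac{[}{]}{0pt}{}{#1}{#2}_{#3}}
\DeclareMathOperator{\sel}{Sel}
\DeclareMathOperator{\Av}{Av}
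\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\CHur}{CHur}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Moments of Tate-Shafarevich groups over function fields]{Moments of $p^\ell$-torsion in Tate-Shafarevich groups of quadratic twists over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Delaunay and Jouhet conjectured a formula for the mixed moments of the numbers of $p^\ell$-torsion elements in the Tate-Shafarevich groups of elliptic curves of a given rank $u$. We prove this formula for the quadratic twists of an elliptic curve over $\F_q(t)$ with squarefree discriminant. Here $p\geq5$, and $q$ is fixed and large in terms of $p$ and of the moment. The result is unconditional for $u=0$. For $u=1$ it assumes that the Tate-Shafarevich groups are finite, as the conjecture itself does. On the way we show that the two root numbers contribute equally to the moments of the Selmer groups, which is the arithmetic content of a question of Poonen.
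\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the average size of the $p^\ell$-torsion in Tate-Shafarevich groups of elliptic curves of fixed rank. Starting from Delaunay's model \cite{Del}, Delaunay and Jouhet \cite[Conjecture 2]{DJ} predicted all these averages. They also showed that the predictions in ranks $0$ and $1$ lead to the same moments for Selmer groups, as the model of Poonen and Rains \cite{PR} suggests. We establish their formula, with its exact value, in families of quadratic twists over a fixed rational function field.

For $p=2$, the distribution in quadratic twist families over number fields is governed by the theorems of Smith \cite{Smi}, and Goldfeld's conjecture over $\Q$ has been announced in \cite{OAI}. For odd $p$, the known averages are those of Selmer groups, with all ranks taken together, as in the work of Bhargava and Shankar \cite{BS}. Over function fields, Feng, Landesman and Rains \cite{FLR} obtained the predicted laws when $q\to\infty$ first. Ellenberg and Landesman \cite{EL} obtained them for quadratic twists when the conductor tends to infinity first and $q\to\infty$ afterwards. The closest result to ours is that of Landesman and Levy \cite{LL}, who computed the moments of the Selmer groups of all twists for a fixed large $q$.

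Two things separate that theorem from the conjecture on Tate-Shafarevich groups. First, twists of rank at least $2$ might have positive density. For a fixed $q$ only finitely many Selmer moments are available, and these cannot exclude it. Secondly, an average over all twists does not say how it is shared between the two root numbers. We settle both points, the first by a $2$-adic argument and the second by a topological one. As far as we know, no moment of $\Sha[p]$ with $p\geq5$ had been determined exactly, in given rank, for a family of elliptic curves over a fixed global field. We prove nothing over $\Q$, nor in ranks $u\geq2$.\medskip

The plan is as follows. Section~\ref{s:def} introduces the averages and states the results. Section~\ref{s:random} bounds the $2$-Selmer group of a random twist. In Section~\ref{s:matrix} we describe the $2^\infty$-Selmer groups of many twists by a single matrix over a group ring, and deduce that almost all twists have rank at most $1$. Section~\ref{s:hurwitz} separates the root numbers by means of Hurwitz spaces. The consequences for Tate-Shafarevich groups are drawn in Section~\ref{s:sha}.

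\section{$u$-averages on quadratic twists and motivations}\label{s:def}

\subsection{Definitions of the averages}
Let $p$ be a prime and $\la=1^{m_1}2^{m_2}\cdots\ell^{m_\ell}$ a partition, with conjugate $\la'$. For an abelian group $G$, put
$$x^\la(G)=|G[p]|^{m_1}|G[p^2]|^{m_2}\cdots|G[p^\ell]|^{m_\ell}.$$
It is shown in \cite{DJ} that the average of $x^\la$ in Delaunay's model for rank $u$ is
$$M_u^S(x^\la)=\sum_{\mu\subseteq\la}C_{\la,\mu}(p^2)\,p^{-|\mu|(2u-1)},$$
where
$$C_{\la,\mu}(z)=\prod_{i\geq1}z^{\mu'_{i+1}(\la'_i-\mu'_i)}\qbi{\la'_i-\mu'_{i+1}}{\la'_i-\mu'_i}{z}.$$
By \cite[Theorem 1]{DJ}, which answers a question of Poonen,
\begin{equation}\label{poonen}
M_0^S(x^\la)=p^{|\la|}M_1^S(x^\la).
\end{equation}

Throughout, $q$ is odd, $K=\F_q(t)$, and $E$ is an elliptic curve over $K$ with conductor $\mathfrak N$. Let $Z$ consist of $\infty$ and the places of bad reduction, and fix a non-square $c_0\in\F_q$. For even $n$, let $\cF_n$ be the set of squarefree polynomials $d$ of degree $n$, with leading coefficient $1$ or $c_0$, which are prime to the finite places of $Z$. The twist $E_d$ by the character $\chi_d$ of $K(\sqrt d)$ has conductor of degree $\deg\mathfrak N+2n$. Thus letting $n$ grow amounts to ordering the twists by conductor.

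We write $\Av_{\mathcal G}$ for the average over a finite set $\mathcal G$. All limits are taken as $n\to\infty$ through even integers, with $q$ and $E$ fixed. The words \emph{almost all} refer to a proportion $1-o(1)$. Put
\begin{align*}
\cF_n^{\pm}&=\{d\in\cF_n: E_d\text{ has root number }\pm1\},\\
\cF_n(u)&=\{d\in\cF_n:\rk E_d(K)=u\text{ and }\Sha(E_d)\text{ is finite}\}.
\end{align*}

\subsection{Motivations}
We consider the curves satisfying the following condition.
\begin{itemize}
\item[(H)] The characteristic is at least $5$, and the minimal discriminant of $E$ is a non-zero reduced divisor on $\PP^1$.
\end{itemize}
Our main result is that the conjecture of Delaunay and Jouhet holds for their twists.

\begin{theorem}\label{main}
Let $p\geq5$ be a prime and $\la$ a partition. There is a constant $C(p,\la)$ such that the following holds whenever $q>C(p,\la)$, $p\nmid q$, and $E$ satisfies {\rm(H)}.
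\begin{enumerate}
\item[(i)] The set $\cF_n(0)$ has density $1/2$ in $\cF_n$, and
$$\lim_n\ \Av_{\cF_n(0)}x^\la(\Sha(E_d))=\sum_{\mu\subseteq\la}C_{\la,\mu}(p^2)\,p^{|\mu|}.$$
\item[(ii)] Assume that $\Sha(E_d)[2^\infty]$ is finite for almost all $d$. Then $\cF_n(1)$ has density $1/2$ in $\cF_n$, and
$$\lim_n\ \Av_{\cF_n(1)}x^\la(\Sha(E_d))=\sum_{\mu\subseteq\la}C_{\la,\mu}(p^2)\,p^{-|\mu|}.$$
\end{enumerate}
\end{theorem}

The theorem rests on two unconditional results. To state the first, put
$$S_\la(d)=|\sel_p(E_d)|^{m_1}|\sel_{p^2}(E_d)|^{m_2}\cdots|\sel_{p^\ell}(E_d)|^{m_\ell}.$$
Poonen's question asked whether the model gives the same Selmer moments in ranks $0$ and $1$. The next statement says that the curves themselves do so, once they are sorted by root number.

\begin{theorem}\label{signs}
Let $p$, $\la$, $q$ and $E$ be as in Theorem~\ref{main}. Then $\cF_n^+$ and $\cF_n^-$ have density $1/2$, and
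$$\lim_n\ \Av_{\cF_n^+}S_\la=\lim_n\ \Av_{\cF_n^-}S_\la=M_0^S(x^\la).$$
\end{theorem}

The second result needs no condition on the size of $q$.

\begin{theorem}\label{corank}
Let $q$ be odd, and assume that the geometric Galois group of $K(E[2])/K$ is $S_3$. Then $\sel_{2^\infty}(E_d)$ has corank at most $1$ for almost all $d\in\cF_n$.
\end{theorem}

This is a function field counterpart of a theorem of Smith \cite{Smi}. The strategy of varying several primes over a grid and controlling a highest-order difference by a Frobenius element is his. That strategy has been applied to quadratic Dirichlet $L$-functions over function fields in \cite{KPS,Cho}. We give a complete proof, which the Riemann hypothesis for curves makes short.\medskip

\noindent{\bf Remark.} Under (H), the module $E[l]$ is geometrically irreducible for every prime $l\nmid q$. Indeed, inertia at each bad place acts by a non-trivial transvection. The character of a stable line would be everywhere unramified, hence geometrically trivial, and would give a non-zero torsion section. This is impossible, since all fibers are irreducible and every non-zero section then has positive height. Taking $l=2$, we see that (H) implies the hypothesis of Theorem~\ref{corank}.

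\section{Random polynomials and $2$-Selmer groups}\label{s:random}

In this section and the next, $E$ is as in Theorem~\ref{corank}.

\subsection{Notations and definitions}
Put $V=E[2]$, with its Weil pairing $\langle\,,\rangle$ taking values in $\F_2$, and let $T_d$ be the $2$-adic Tate module of $E_d$. For a place $v$, let $\cL_v(d)\subseteq H^1(K_v,V)$ be the Kummer image for $E_d$. It is the image of $H^1(K_v,T_d)$, is its own orthogonal complement, and depends only on the square class of $d$ in $K_v$.

For $v\notin Z$, this subspace has dimension $\dim V^{\Frob_v}$. It is the unramified subspace if $v\nmid d$, and it meets the unramified subspace trivially if $v\mid d$. We call $v\notin Z$ \emph{inert} if $\Frob_v$ has order $3$ on $V$. In that case $H^i(K_v,V)=0$ for all $i$.

\begin{lemma}\label{indep}
Let $G_1$ be the kernel of a surjection $G_K\to S_3\times\Delta$, where the first component is the action on $V$ and $\Delta$ is a finite $2$-group. If $x_1,\dots,x_r\in H^1(K,V)$ are linearly independent, then $(x_1,\dots,x_r):G_1\to V^r$ is surjective.
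\end{lemma}
\begin{proof}
The group $S_3\times\Delta$ has a normal subgroup of order $3$ without non-zero fixed vectors in $V$, so $H^1(S_3\times\Delta,V)=0$. Hence the $x_i$ remain independent on $G_1$. The image is a Galois submodule of $V^r$, and $V$ is absolutely irreducible, so the image is all of $V^r$.
\end{proof}

A prime of $\F_q[t]$ will be called \emph{large} if its degree is at least $(\log n)^2$, and \emph{small} otherwise. We use Chebotarev's theorem \cite[\S6.4]{FJ} in the following situation. The field $L$ is Galois over $K$ of degree $n^{O(1)}$, and is a $2$-extension of $K(E[2])$ unramified outside a set of places of $K$ of total degree $O(n)$. Since $L/K(E[2])$ is tame, $L$ has genus $n^{O(1)}$. Therefore, for $D\geq(\log n)^2$, the Frobenius classes of the primes of degree $D$ are equidistributed in the corresponding coset of the geometric subgroup of $\Gal(L/K)$. The relative error for each class is $o(1)$, uniformly in $L$ and $D$.

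By quadratic reciprocity, the square class of a monic prime $P$ at a finite place $v$ is determined by $\deg P$ and by its Frobenius in $K(\sqrt v)$. At $\infty$ it is determined by $\deg P$.

Call $d\in\cF_n$ \emph{regular} if it has at most $3\log\log n$ small prime factors, if the number of its large prime factors lies between $\frac12\log n$ and $2\log n$, and if these have distinct degrees. Almost all $d$ are regular, by the usual first and second moment estimates for the number of prime factors. Fix the leading coefficient, the small factors and the degrees of the large factors of a random regular $d$. Then its large factors $P_1,\dots,P_\omega$ are independent and uniformly distributed among the primes of these degrees. Each is inert with probability $1/3+o(1)$.

\subsection{The size of the $2$-Selmer group}
The following argument is a crude form of the Markov model of Klagsbrun, Mazur and Rubin \cite{KMR}. The precise distribution over function fields is studied by Park \cite{Park}.

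\begin{proposition}\label{tight}
The average of $|\sel_2(E_d)|$ over the regular $d\in\cF_n$ is bounded.
\end{proposition}
\begin{proof}
Condition on the data just described. Let $\Sigma_i$ consist of $Z$, the small factors of $d$, and $P_1,\dots,P_i$. Let $\sel^{(i)}\subseteq H^1(K,V)$ be defined by the conditions $\cL_v(d)$ at $v\in\Sigma_i$ and the unramified condition elsewhere, and let $r_i$ be its dimension. Then $\sel^{(\omega)}=\sel_2(E_d)$, and $r_i\leq2|\Sigma_i|+O(1)$. In particular $2^{r_0}\ll(\log n)^5$.

Write $r=r_{i-1}$ and $\tau=\dim V^{\Frob_{P_i}}$. Let $\rho$ be the dimension of the image of $\sel^{(i-1)}$ in $H^1(K_{P_i},V)$. The group with the strict condition at $P_i$ has dimension $r-\rho$. By Poitou-Tate duality, the group with no condition at $P_i$ has a local image of dimension $\tau$. That image contains $\rho$ independent unramified classes, so it meets $\cL_{P_i}(d)$ in dimension at most $\tau-\rho$. Hence
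$$r_i\leq r+\tau-2\rho.$$

Now fix the $P_j$ with $j\neq i$, and the square classes of $P_i$ at the places of $\Sigma_{i-1}$. This determines $\sel^{(i-1)}$. By Lemma~\ref{indep}, this group cuts out an extension with Galois group $V^r\rtimes S_3$, whose commutator subgroup is $V^r\rtimes A_3$. The conditions on $P_i$ are abelian. So, up to a relative error $o(1)$, its Frobenius is distributed as a mixture of the uniform laws on the two cosets of $V^r\rtimes A_3$.

The mean of $2^{-\tau}$ is $1/2$ on one coset and $3/4$ on the other. Given the action on $V$, the localization map is a uniform linear map to a space of dimension $\tau$, so $\rho<\tau$ has probability at most $3\cdot2^{-r}$. For large $n$, it follows that
$$\mathbb E(2^{r_i})\leq\tfrac45\,\mathbb E(2^{r_{i-1}})+13.$$
As $\omega\geq\frac12\log n$, we get $\mathbb E(2^{r_\omega})\leq65+o(1)$.
\end{proof}

\section{The matrices $M(\bP)$}\label{s:matrix}

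\subsection{Construction}
Fix an integer $\kappa\geq2$. Almost all $d$ are regular and have at least $\kappa$ large inert factors. For such a $d$, let $P_1^*,\dots,P_\kappa^*$ be those of smallest degree, and let $\Sigma$ consist of $Z$ and all the other prime factors. Let $\cP_i$ be the set of monic inert primes $P\neq P_i^*$ which have the same degree as $P_i^*$ and the same square class at each place of $\Sigma$.

Replacing each $P_i^*$ by an arbitrary element of $\cP_i\cup\{P_i^*\}$ gives a set of polynomials, which we call a \emph{cell}. The cells partition the set of $d$ under consideration. Since inert primes have no local cohomology, the subgroup $\sel_2(E_d)\subseteq H^1(K,V)$ is constant on a cell.

Fix a cell, with base point $d_*$, and a basis $x_1,\dots,x_r$ of its $2$-Selmer group. By Chebotarev's theorem, $|\cP_i|\to\infty$ uniformly. So the polynomials $d(\bP)$ indexed by $\bP=(P_1,\dots,P_\kappa)\in\prod_i\cP_i$ make up almost all of the cell.

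For $P\in\cP_i$, let $\psi_P:G_K\to\F_2$ be the character of $K(\sqrt{PP_i^*})$. It vanishes on the decomposition groups at $\Sigma$. Together these characters define a surjection
$$G_K\longrightarrow\Gamma=\prod_{P\in\bigcup_i\cP_i}\langle g_P\rangle,\qquad g_P^2=1,$$
which maps the inertia group at $P$ onto $\langle g_P\rangle$.

Put $\Lambda=\Z_2[\Gamma]$ and $t_P=g_P-1$. The monomials $t^J=\prod_{P\in J}t_P$ form a basis of $\Lambda$. The passage from $d_*$ to $d(\bP)$ corresponds to the character sending $t_P$ to $-2$ if $P$ occurs in $\bP$, and to $0$ otherwise. So a matrix $M=\sum_JM_Jt^J$ over $\Lambda$ specializes to
\begin{equation}\label{expand}
M(\bP)=\sum_{J\subseteq\{P_1,\dots,P_\kappa\}}(-2)^{|J|}M_J.
\end{equation}

Let $S$ be the union of $\Sigma$, the $\cP_i$ and the $P_i^*$, and let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$. For a finite $\F_2[\Gamma]$-module $N$, put
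$$\sel(N)=\{\alpha\in H^1(G_S,V\otimes N):\ \alpha_v\in\cL_v(d_*)\otimes N\text{ for }v\in\Sigma\}.$$
The module $V\otimes N$ has no cohomology at the places of $S\setminus\Sigma$. Hence, at such a place, a cocycle $\alpha$ is the coboundary of a unique element $a_v\in V\otimes N$.

\begin{lemma}\label{complex}
There is a matrix $M\in\Mat_r(\Lambda)$, with entries in the maximal ideal, which has the following properties.
\begin{enumerate}
\item[(i)] The rank of $\ker M(\bP)$ is at least the corank of $\sel_{2^\infty}(E_{d(\bP)})$.
\item[(ii)] Functorially in $N$, the kernel of $M$ on $N^r$ is $\sel(N)$, and its cokernel is dual to $\sel(N^\vee)$. For $N=\F_2$, the standard basis of the kernel is $(x_i)$ and that of the cokernel is the dual basis.
\item[(iii)] Suppose that $g_P$ acts trivially on $N$. Let $M'_P$ be the coefficient of $t_P$ in $M$, viewed as a matrix over the ring generated by the other variables. Let $\alpha$ and $\beta$ be cocycles representing classes of $\sel(N)$ and $\sel(N^\vee)$, and suppose that $\alpha\cup\beta=\partial\xi$ on $G_S$. Then
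\begin{equation}\label{pairing}
(M'_P\alpha,\beta)=\sum_{v\in S\setminus\Sigma}\inv_v(\psi_P\cup\xi_v),\qquad\xi_v=\xi+a_v\cup\beta\in H^1(K_v,\F_2).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
We use the Selmer complexes of \cite[Chapter 6]{Nek}. Let $\cC$ be the Selmer complex of $T_{d_*}\otimes\Lambda$ with local condition $(\tau_{\leq1}R\Gamma(K_v,T_{d_*}))\otimes\Lambda$ at $v\in\Sigma$. This makes sense because the decomposition group at $v$ maps trivially to $\Gamma$. At the other places of $S$, the local complex is acyclic. The complex $\cC$ is perfect over $\Lambda$, and its formation commutes with derived base change.

For an $\F_2[\Gamma]$-module $N$, the local condition at $v\in\Sigma$ of $\cC\otimes^LN$ has cohomology $H^0(K_v,V)\otimes N$ in degree $0$ and $\cL_v(d_*)\otimes N$ in degree $1$, and no other cohomology. Thus $H^1(\cC\otimes^LN)=\sel(N)$. By Poitou-Tate duality, $H^2(\cC\otimes^LN)$ is dual to $\sel(N^\vee)$. The groups $H^0$ and $H^3$ vanish, because $V\otimes N$ and $V\otimes N^\vee$ have no invariants.

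Taking $N=\F_2$, we see that $\cC$ has a minimal model $M:\Lambda^r\to\Lambda^r$ in degrees $1$ and $2$. A suitable choice of bases gives (ii). The kernel of $M(\bP)$ is $H^1(G_S,T_{d(\bP)})$, which contains the Tate module of the Selmer group. This gives (i).

For (iii), recall the formula for the duality (compare \cite{MS}). A class in $H^2$ is given by a global $2$-cocycle $a$ and local cochains $e_v$ with $\partial e_v=a$. Its pairing with $\beta$ is $\sum_v\inv_v(e_v\cup\beta+\eta)$, where $\partial\eta=a\cup\beta$. Now $M'_P$ induces the connecting map of
$$0\to N\xrightarrow{\ t_P\ }N\otimes\F_2[\langle g_P\rangle]\to N\to0.$$
This map sends $\alpha$ to the class given by $a=\psi_P\cup\alpha$, with $e_v=0$ for $v\in\Sigma$ and $e_v=\psi_P\cup a_v$ for $v\in S\setminus\Sigma$. Take $\eta=\psi_P\cup\xi$. The terms at $\Sigma$ vanish, and \eqref{pairing} follows.
\end{proof}

\subsection{Equidistribution of the leading coefficients}
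Fix $2\leq k\leq\kappa$ and an integer $b$. For $i<k$, choose a subset $X_i\subseteq\cP_i$ with $b$ elements, and put $X=X_1\times\dots\times X_{k-1}$. We regard an element $I\in X$ as a set of $k-1$ primes.

Let $\Gamma_X$ be the quotient of $\Gamma$ corresponding to the primes of $\bigcup_{i<k}X_i$. Let $R$ be the quotient of $\F_2[\Gamma_X]$ by the products $t_Qt_{Q'}$ with $Q,Q'$ in the same $X_i$. It has a basis of monomials. Those of top degree are the $b^{k-1}$ monomials $t^I$, $I\in X$, and they are killed by the maximal ideal. There are $O_k(b^{k-2})$ other monomials.

Write $\bar M$ for the image of $M$ in $\Mat_r(R)$. For $P\in\cP_k$, write $\bar M'_P$ for the image of $M'_P$. The coefficient of $t^I$ in $\bar M'_P$ is $M_{I\cup\{P\}}$ modulo $2$. Finally, put
$$\mathcal J=\Mat_r(R)\bar M+\bar M\Mat_r(R).$$

\begin{proposition}\label{equi}
Let $f:\Mat_r(R)\to\F_2$ be a linear form vanishing on $\mathcal J$. Assume that $f(t^IA)=1$ for some $I\in X$ and some alternating matrix $A\in\Mat_r(\F_2)$. Then
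$$\Av_{P\in\cP_k}(-1)^{f(\bar M'_P)}=o(1),$$
uniformly in all the choices when $r$, $\kappa$ and $b$ are bounded.
\end{proposition}
\begin{proof}
Let $N$ be the quotient of $R^r$ by the submodule generated by the rows of $\bar M$. Let $\alpha_i\in N$ be the class of the $i$th basis vector. Then $\bar M$ kills $\alpha=(\alpha_i)$. Since $f$ vanishes on $\Mat_r(R)\bar M$, there are $\beta_j\in N^\vee$ such that
$$f(B)=\sum_{i,j}\beta_j(B_{ji}\alpha_i)\qquad(B\in\Mat_r(R)).$$
Since $f$ vanishes on $\bar M\Mat_r(R)$, the form $\beta=(\beta_j)$ vanishes on $\bar MN^r$. By Lemma~\ref{complex}, $\alpha\in\sel(N)$, $\beta\in\sel(N^\vee)$ and $f(\bar M'_P)=(M'_P\alpha,\beta)$.

\emph{The dependence on $P$.} Let $S_X$ consist of $\Sigma$, the $X_i$, and the $P_i^*$ with $i<k$. The classes $\alpha$ and $\beta$ are unramified outside $S_X$, and we choose cocycles on $G_{S_X}$ representing them. Their cup product is locally trivial at each place of $S_X$. As the ring of $S_X$-integers is principal, it is globally trivial: $\alpha\cup\beta=\partial\xi$ on $G_{S_X}$.

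We now examine \eqref{pairing}. The term at $P_k^*$ is $\xi_{P_k^*}(\Frob)$, which does not depend on $P$. The terms at $v\in S_X\setminus\Sigma$ are fixed multiples of $\psi_P(\Frob_v)$. The term at $P$ is $\xi_P(\Frob_P)$. All other terms vanish, because both characters are unramified there. Hence $f(\bar M'_P)=\Phi(\Frob_P)$, where
$$\Phi(\sigma)=\xi(\sigma)+\big\langle(\sigma-1)^{-1}\alpha(\sigma),\beta(\sigma)\big\rangle+\theta(\sigma)+\text{constant}.$$
Here $\sigma$ has order $3$ on $V$, and $\theta$ is a quadratic character unramified outside $S_X$.

\emph{A commutator.} Let $G_1$ be the kernel of $G_K\to S_3\times\Gamma_X$. On $G_1$ the maps $\alpha$ and $\beta$ are homomorphisms, and
$$\xi(\sigma\tau)=\xi(\sigma)+\xi(\tau)+\langle\alpha(\sigma),\beta(\tau)\rangle.$$
For a prime $Q\in I$, choose an inertia element $\gamma_Q$ at $Q$ mapping to $g_Q$. It acts trivially on $V$. So replacing $\sigma\in G_1$ by the commutator $[\gamma_Q,\sigma]$ multiplies $\alpha(\sigma)$ and $\beta(\sigma)$ by $t_Q$. Doing this for all $Q\in I$ gives an element $\sigma'\in G_1$ with $\alpha(\sigma')=t^I\alpha(\sigma)$ and $\beta(\sigma')=t^I\beta(\sigma)$. For $\tau\in G_1$, the commutator $z=[\sigma',\tau]$ satisfies $\alpha(z)=\beta(z)=0$ and
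$$\xi(z)=\langle t^I\alpha(\sigma),\beta(\tau)\rangle+\langle t^I\alpha(\tau),\beta(\sigma)\rangle.$$

The group $\Gamma$ acts trivially on $N_0=t^IN$. By the functoriality in Lemma~\ref{complex}(ii), we have $t^I\alpha=\sum_ix_i\otimes t^I\alpha_i$, and the restriction of $\beta$ to $N_0$ is $\sum_jx_j\otimes\beta_j|_{N_0}$. Putting $F_{ji}=\beta_j(t^I\alpha_i)$, we obtain
$$\xi(z)=\sum_{i,j}(F_{ji}+F_{ij})\langle x_i(\sigma),x_j(\tau)\rangle.$$
The hypothesis $f(t^IA)=1$ shows that $F$ is not symmetric. By Lemma~\ref{indep}, we can choose $\sigma$ and $\tau$ so that $\xi(z)=1$.

\emph{Conclusion.} The element $z$ acts trivially on $V\otimes N$ and on every abelian extension of $K$. So multiplication by $z$ preserves the Frobenius conditions which define $\cP_k$, while $\Phi(z\sigma)=\Phi(\sigma)+1$. Both $\Phi$ and these conditions factor through the field cut out by $V$, $\Gamma_X$, $\alpha$, $\beta$, $\xi$ and the $\sqrt v$ for finite $v\in S_X$. That field has degree $O(2^{|\Sigma|})=n^{O(1)}$, and is a $2$-extension of $K(E[2])$ unramified outside $S_X$. Chebotarev's theorem finishes the proof.
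\end{proof}

\subsection{Proof of Theorem~\ref{corank}}
Fix linearly independent vectors $x,y\in\F_2^r$. Say that $\bP$ has \emph{level $k$} if $x$ and $y$ have lifts $\tilde x,\tilde y\in\Z_2^r$ such that
$$M(\bP)\tilde x\equiv0,\qquad\tilde y^{\,T}M(\bP)\equiv0\pmod{2^k}.$$
Let $\rho_k$ be the proportion of tuples $\bP$ of level $k$. We claim that, for bounded $r$ and $2\leq k\leq\kappa$,
\begin{equation}\label{halving}
\rho_{k+1}\leq\tfrac12\rho_k+o(1).
\end{equation}

Fix $P_{k+1},\dots,P_\kappa$, and specialize the variables attached to $\cP_{k+1},\dots,\cP_\kappa$ accordingly. We keep the notation $M_J$ for the new coefficients, which are unchanged modulo $2$. Choose $X$ as above. For $I\in X$ and $P\in\cP_k$, formula \eqref{expand} reads
$$M(I,P)=\sum_{J\subseteq I}(-2)^{|J|}M_J+\sum_{J\subsetneq I}(-2)^{|J|+1}M_{J\cup\{P\}}+(-2)^kM_{I\cup\{P\}}.$$
Call \emph{lower datum} of $P$ the family of the $M_{J\cup\{P\}}$ modulo $2^k$, for all proper subsets $J$ of elements of $X$. It takes at most $2^{O(b^{k-2})}$ values. It determines the first two sums modulo $2^{k+1}$. In particular it determines the set $Y\subseteq X$ of those $I$ for which $(I,P)$ has level $k$.

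For $I\in Y$, the number $\tilde y^{\,T}M(I,P)\tilde x$ modulo $2^{k+1}$ does not depend on the lifts witnessing level $k$. It is zero if $(I,P)$ has level $k+1$. Define
$$\Theta:\Mat_r(R)\to\F_2^X,\qquad\Theta(B)=(y^TB_Ix)_{I\in X},$$
where $B_I$ is the coefficient of $t^I$. We have shown that the lower datum determines a function $g:Y\to\F_2$ such that
\begin{equation}\label{necessary}
(I,P)\text{ has level }k+1\quad\Longrightarrow\quad I\in Y\ \text{ and }\ \Theta(\bar M'_P)_I=g(I).
\end{equation}

Put $W=\Theta(\mathcal J)$. The entries of $\bar M$ lie in the maximal ideal. So the top coefficients of $B\bar M$ and $\bar MB$ involve only the coefficients of $B$ of lower degree, and $\dim W=O(b^{k-2})$. As $x$ and $y$ are independent, there is an alternating matrix $A$ with $y^TAx=1$. Hence Proposition~\ref{equi} applies to every non-zero linear form on $\F_2^X/W$, composed with $\Theta$. It shows that $\Theta(\bar M'_P)$ is asymptotically uniform modulo $W$.

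Let $\delta>0$. Let $\mathcal B\subseteq\F_2^X$ be the set of vectors which, for some lower datum, agree with $g$ at more than $|Y|/2+\delta|X|$ points of $Y$. By Hoeffding's inequality and a union bound, the proportion of $P$ with $\Theta(\bar M'_P)\in\mathcal B$ is at most
$$(1+o(1))\,|W|\,\frac{|\mathcal B|}{2^{|X|}}\leq(1+o(1))\,2^{O(b^{k-2})}\exp(-2\delta^2b^{k-1}).$$
This is less than $\delta$ if we fix $b$ large enough and then take $n$ large. For all other $P$, \eqref{necessary} shows that at most $|Y|/2+\delta|X|$ elements $I$ give level $k+1$. Averaging over $P$, over the subsets $X_i$ and over $P_{k+1},\dots,P_\kappa$ yields $\rho_{k+1}\leq\frac12\rho_k+2\delta$. This proves \eqref{halving}, and so $\rho_{\kappa+1}\leq2^{1-\kappa}+o(1)$.

Suppose that $\sel_{2^\infty}(E_{d(\bP)})$ has corank at least $2$. Then the right and left kernels of the square matrix $M(\bP)$ both have rank at least $2$. They are saturated, so their reductions contain independent vectors $x$ and $y$ respectively. For this pair, $\bP$ has level $\kappa+1$.

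Thus, in a cell with $r\leq r_0$, the proportion of twists of corank at least $2$ is at most $4^{r_0}2^{1-\kappa}+o(1)$. By Proposition~\ref{tight}, the cells with $r>r_0$ make up a proportion $O(2^{-r_0})$ of $\cF_n$. We let $n$, then $\kappa$, then $r_0$ tend to infinity. \qed

\section{Links with Hurwitz spaces}\label{s:hurwitz}

From now on $E$ satisfies (H), and $p\geq5$ does not divide $q$.

\subsection{Two theorems of Landesman and Levy}
The first is \cite[Theorem 1.1.4]{LL}. Its hypotheses hold under (H), by the remark in Section~\ref{s:def}. It states that, for a finite $\Z/p^\ell\Z$-module $H$ and for $q$ larger than a constant depending only on $H$, the average over $\cF_n$ of the number of surjections $\sel_{p^\ell}(E_d)\to H$ tends to $|\Sym^2H|$.

These are the moments of the distribution of \cite{BKLPR}; see \cite[Proposition 2.3.1]{EL}. That distribution is the equal mixture of the $p^\ell$-torsion of Delaunay's group for $u=0$, and of the sum of $\Z/p^\ell\Z$ and the $p^\ell$-torsion of his group for $u=1$. Put $H_\la=\bigoplus_i\Z/p^{\la_i}\Z$. Since $E_d$ has no rational $p$-torsion, $S_\la(d)$ is the number of homomorphisms from $\sel_{p^\ell}(E_d)$ to $H_\la$. Summing over the subgroups of $H_\la$ and using \eqref{poonen}, we get for large $q$
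\begin{equation}\label{total}
\lim_n\ \Av_{\cF_n}S_\la=\tfrac12M_0^S(x^\la)+\tfrac12p^{|\la|}M_1^S(x^\la)=M_0^S(x^\la).
\end{equation}

The second theorem is topological. A finite rack $(c,\triangleright)$ defines an action of the braid group on tuples of elements of $c$, hence a finite cover of the configuration space of $\C$. Let $c_1,\dots,c_\upsilon$ be the orbits of $c$ acting on itself. Let $\CHur^c_{n_1,\dots,n_\upsilon}$ be the part of the cover corresponding to the tuples which generate $c$ and have $n_i$ entries in $c_i$. Let $c/c_1$ be the quotient rack in which $b$ is identified with $a\triangleright b$ for all $a\in c_1$.

\begin{theorem}[{\cite[Theorem 1.4.6]{LL}}]\label{LL}
There are constants $I_0$ and $J_0$, depending only on $|c_1|$ and on the largest order of an element of $c_1$ acting on $c$, with the following property. If $n_1>I_0i+J_0$, then the map from any component of $\CHur^c_{n_1,\dots,n_\upsilon}$ to the corresponding component of $\CHur^{c/c_1}_{n_1,\dots,n_\upsilon}$ is an isomorphism on $H_i(\,\cdot\,,\Q)$.
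\end{theorem}

\subsection{A vanishing theorem}
Let $A=(\Z/p^\ell\Z)^2\otimes H_\la$. Let $Z_0\subset\C$ be a finite set with at least three points. Consider a representation of $\pi_1(\C\setminus Z_0)$ in $\mathrm{SL}_2(\Z/p^\ell\Z)$ which is irreducible modulo $p$. Assume that its local monodromies $u_z$, $z\in Z_0$, are transvections which are non-trivial modulo $p$.

For a configuration $D$ of $n$ points of $\C\setminus Z_0$, twist this representation by the character sending the loops around the points of $D$ to $-1$ and those around $Z_0$ to $1$. A cocycle with values in the twisted module $A$ is the same thing as a family of affine maps of $A$, one for each standard loop. For each point of $D$ it is a reflection $a\mapsto2f-a$, whose \emph{center} $f$ is arbitrary. For each $z\in Z_0$ it is a map $g_z$ with linear part $u_z$. Let $\widetilde Y_n$ be the set of cocycles for which every $g_z$ has a fixed point.

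We take the base point near $\infty$. Then $\pi_1(\Conf_n(\C\setminus Z_0))$ acts on $\widetilde Y_n$ by the usual braid moves. Let $\eps$ be the character of this group given by the parity of the total winding number of $D$ around $Z_0$.

\begin{proposition}\label{vanishing}
There are constants $I_0\geq1$ and $J_0\geq0$, depending only on $|A|$, such that for even $n$
$$H_i\big(\Conf_n(\C\setminus Z_0),\Q[\widetilde Y_n]\otimes\eps\big)=0\qquad\text{if}\quad n/2>I_0i+J_0.$$
\end{proposition}

We first treat the case of two punctures. Suppose that $u_1$ and $u_2$ are transvections, non-trivial modulo $p$, whose directions are independent modulo $p$. Define $\widetilde Y^0_j$ and $\eps$ as above for the plane punctured at $0$ and $1$, with monodromies $u_1$ and $u_2$. Put $B=\pi_1(\Conf_j(\C\setminus\{0,1\}))$.

\begin{lemma}\label{two}
There are constants $I_0$ and $J_0$, depending only on $|A|$, such that $H_i(B,\Q[\widetilde Y_j^0]\otimes\eps)=0$ for $j>I_0i+J_0$.
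\end{lemma}
\begin{proof}
\emph{A rack.} Let $G=A\rtimes\langle-1,u_1,u_2\rangle$ and $e=2|G|$. Consider three disjoint sets, which we call colors:
$$c_1=\{\text{reflections of }A\},\qquad c_2=G\times\Z/2\Z\times\Z/e\Z,\qquad c_3=G\times\Z/2\Z.$$
Each element of $c=c_1\sqcup c_2\sqcup c_3$ acts on the $G$-coordinate of the others by conjugation by its own $G$-coordinate. In addition, the elements of $c_1$ add $1$ to the $\Z/2\Z$-coordinates in $c_2$ and $c_3$, and the elements of $c_3$ add $1$ to the $\Z/e\Z$-coordinate in $c_2$. These translations commute with all the other operations and depend only on the colors, so $c$ is a rack. The elements of $c_1$ act with order $2$. Let $\iota$ be the automorphism of $c$ which adds $1$ to the $\Z/2\Z$-coordinate in $c_2$ and fixes $c_1$ and $c_3$.

Consider tuples with $j$ entries of color $1$ and one entry of each other color. The corresponding configuration space is the product of the affine group and $\Conf_j(\C\setminus\{0,1\})$. Its fundamental group is $\Z\times B$, where $\Z$ is generated by the full twist. The $\Z/2\Z$-coordinates record the winding parities of the points of color $1$ around the two other points. The $\Z/e\Z$-coordinate records the linking number of these two points.

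Let $\Omega\simeq\widetilde Y_j^0\times(\Z/2\Z)^2$ be the set of tuples whose $G$-coordinates lie in $\widetilde Y^0_j$ and whose $\Z/e\Z$-coordinate is $0$. It is stable under $B$. The full twist adds $1$ to the $\Z/e\Z$-coordinate, and its $e$th power acts trivially. Hence the union of the components of the Hurwitz space which meet $\Omega$ has homology
$$H_*(S^1,\Q)\otimes H_*(B,\Q[\Omega]).$$
Now $\Q[\widetilde Y_j^0]\otimes\eps$ is a direct summand of $\Q[\Omega]$ on which $\iota$ acts by $-1$. So it suffices to show that $\iota$ preserves each of these components, and acts trivially on its $H_i$ in the stated range.

\emph{The generated subrack.} Let $c'$ be the subrack generated by a tuple of $\Omega$, and put $c_i'=c'\cap c_i$. Let $g_1$ be the $G$-coordinate of the entry of color $2$. The set of centers of the elements of $c_1'$ is stable under $(f,f')\mapsto2f-f'$. As $|A|$ is odd, it is a coset $f+A'$ of a subgroup, and $c'_1$ acts transitively on itself. So $c'_1$, $c'_2$ and $c'_3$ are the orbits of $c'$.

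The subgroup $A'$ is stable under $u_1$ and $u_2$. In the basis given by their directions, $A=H_\la\oplus H_\la$, and $u_1-1$ and $u_2-1$ are unit multiples of the two off-diagonal matrix units. Therefore $A'=H'\oplus H'$ for a subgroup $H'$, and
$$A'\cap(u_1-1)A=(u_1-1)A'.$$
Since $g_1$ preserves $f+A'$ and has a fixed point in $A$, the element $g_1f-f$ lies in this intersection. It follows that $g_1$ has a fixed point in $f+A'$. The reflection with that center lies in $c'_1$ and commutes with $g_1$. Conjugating, we obtain the following property.
\begin{itemize}
\item[$(*)$] For each $b\in c'_2$ there is an $a\in c_1'$ with $b\triangleright a=a$ and $a\triangleright b=\iota(b)$.
\end{itemize}
In particular $\iota$ preserves $c'$ and induces the identity on $c'/c_1'$.

\emph{The component is stable.} If $j>2|A|$, three entries of color $1$ are equal. By braid moves we make two of them adjacent, while the third keeps its value. The pair acts trivially on $c$. So it can be moved to any position without changing the other entries, and it can be acted on by any of the other entries. These still generate $c'$. Hence the pair can be replaced by $(a,a)$ for any $a\in c'_1$.

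Choose $a$ as in $(*)$ for the current entry $b$ of color $2$, and place the pair next to $b$. Turning one of its two points once around $b$ changes $b$ to $\iota(b)$ and changes nothing else. So $\iota$ preserves the component of our tuple.

This is a component of $\CHur^{c'}_{j,1,1}$, and its map to $\CHur^{c'/c_1'}_{j,1,1}$ is invariant under $\iota$. By Theorem~\ref{LL} that map is injective on $H_i$ for $j>I_0i+J_0$, so $\iota$ acts trivially on $H_i$. As $|c_1'|\leq|A|$, the constants can be chosen in terms of $|A|$ alone.
\end{proof}

To pass to any number of punctures, we cover the configuration space by open sets which split as products. This device is in the spirit of Ellenberg and Shusterman \cite{ES}.

\begin{proof}[Proof of Proposition~\ref{vanishing}]
By irreducibility, two members of a standard system of loops around $Z_0$ give transvections whose directions are independent modulo $p$. Join the two corresponding points along the paths of these loops by an arc $\gamma_0$. Choose a disjoint arc $\gamma_1\subset\PP^1(\C)$ passing through $\infty$ and all the other points of $Z_0$. The complement of the two arcs is an open annulus $S^1\times(0,1)$. Extend the second coordinate to a function $h$, equal to $0$ on $\gamma_0$ and to $1$ on $\gamma_1$. We take all these objects piecewise linear.

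For a configuration, let $h_1\leq\dots\leq h_n$ be the values of $h$ at its points. For $n/2\leq j<n$, let $U_j$ be the open set where $h_j<h_{j+1}$. Outside $\bigcup_jU_j$, at least $n/2+1$ points lie on the same level set of $h$. This is a closed condition of codimension at least $n/2$. So, for any local coefficients, $H_i(\bigcup_jU_j)$ surjects onto the homology of the whole space when $i<n/2$.

Consider an intersection of some of the $U_j$, and let $j$ be the least index which occurs. The possible choices of separating levels form a convex set, and these levels can be moved to fixed positions. Hence the intersection is homotopy equivalent to a product of configuration spaces. The first factor parametrizes $j\geq n/2$ points in a disc around $\gamma_0$ with its two punctures removed.

Braids supported in that disc leave the values of a cocycle on the outer loops unchanged. So the restriction of $\Q[\widetilde Y_n]\otimes\eps$ to the first factor is a sum of copies of $\Q[\widetilde Y^0_j]\otimes\eps$. By Lemma~\ref{two} and the Leray spectral sequence for the projection to the other factors, the intersection has no homology in the degrees $i$ with $n/2>I_0i+J_0$. By the Mayer-Vietoris spectral sequence, the same holds for the union.
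\end{proof}

\subsection{Proof of Theorem~\ref{signs}}
The character $\chi_d$ is unramified along $Z$. Comparing local root numbers gives
$$w(E_d)=w(E)\chi_d(\mathfrak N).$$
Fix the leading coefficient of $d$. Then $d$ ranges over the $\F_q$-points of $\Conf_n(U)$, where $U=\PP^1\setminus Z$. Up to a constant sign, $\chi_d(\mathfrak N)$ is the quadratic character of $\prod_zd(z)$, the product being over the finite geometric points of $Z$. So it is the trace function of a rank one sheaf $\eps$, whose monodromy is the character considered above.

Let $A_d=E_d[p^\ell]\otimes H_\la$, viewed as a sheaf on the complement of $Z$ and of the zeros of $d$. Let $j$ be the inclusion of this open set in $\PP^1$. The geometric component groups of $E_d$ have order prime to $p$, so the Selmer conditions are the unramified ones. Moreover $A_d$ has no geometric invariants. Hence $S_\la(d)$ is the number of fixed points of Frobenius on
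$$Y_d=H^1\big(\PP^1_{\overline\F_q},j_*A_d\big).$$
As all the ramification is tame, these sets are the fibers of a finite \'etale cover $Y$ of $\Conf_n(U)$; see \cite[\S5]{EL}. For an auxiliary prime $l\nmid q$, the trace formula expresses $\sum_d\chi_d(\mathfrak N)S_\la(d)$ in terms of $H^*_c(\Conf_n(U)_{\overline\F_q},\Q_l[Y]\otimes\eps)$.

We compare with characteristic $0$ as in \cite[\S7]{EVW} and \cite{EL}. The curve $U$ and the tame sheaf $E[p^\ell]$ lift to the Witt vectors of $\overline\F_q$, and so do $Y$ and $\eps$. The ordered configuration space of the lift has a relative normal crossings compactification. Therefore the cohomology groups on the two geometric fibers agree.

Over $\C$, the set $Y_d$ is the quotient, by the coboundaries, of the subset of $\widetilde Y_n$ defined by the local condition at $\infty$. That subset is stable under the braid group. So $\Q[Y]$ is a direct summand of $\Q[\widetilde Y_n]$. By Proposition~\ref{vanishing} and Poincar\'e duality, $H_c^{2n-i}$ vanishes for $i<(n/2-J_0)/I_0$.

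The Fox-Neuwirth decomposition of the configuration space has $O_E(3^n)$ cells, and $|Y_d|\ll|A|^n$. So the total dimension of the cohomology is $O((3|A|)^n)$. By Deligne's theorem, the eigenvalues of Frobenius on $H_c^{2n-i}$ have absolute value at most $q^{n-i/2}$. We conclude that
$$\sum_{d\in\cF_n}w(E_d)S_\la(d)\ll(3|A|)^n\,q^{\,n-n/(4I_0)},$$
with an implied constant independent of $n$. If $q>(3|A|)^{4I_0}$, this is $o(|\cF_n|)$, since $|\cF_n|\gg q^n$.

Applied to the empty partition, this shows that each sign has density $1/2$. Applied to $\la$ and combined with \eqref{total}, it gives the two limits. \qed

\section{Consequences for the heuristics on Tate-Shafarevich groups}\label{s:sha}

\subsection{Proof of Theorem~\ref{main}}
Take $C(p,\la)$ large enough for Theorem~\ref{signs} to hold for $\la$, and for \eqref{total} to hold for the partition $1^{2m_1}2^{2m_2}\cdots\ell^{2m_\ell}$. Then $\Av_{\cF_n}S_\la^2$ is bounded. By the Cauchy-Schwarz inequality,
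\begin{equation}\label{negligible}
\sum_{d\in\mathcal E_n}S_\la(d)=o(|\cF_n|)\qquad\text{whenever}\quad|\mathcal E_n|=o(|\cF_n|).
\end{equation}

We use two known facts over function fields. The corank of $\sel_{2^\infty}(E_d)$ is even exactly when $w(E_d)=1$ \cite{TY}. If one primary component of $\Sha(E_d)$ is finite, then $\Sha(E_d)$ is finite \cite{Tate,Mil}.

The first fact gives $\cF_n(0)\subseteq\cF_n^+$ and $\cF_n(1)\subseteq\cF_n^-$. Together with Theorem~\ref{corank}, it also shows that the corank is $0$ for almost all $d\in\cF_n^+$ and $1$ for almost all $d\in\cF_n^-$. By the second fact, almost all of $\cF_n^+$ lies in $\cF_n(0)$. Under the assumption of (ii), almost all of $\cF_n^-$ lies in $\cF_n(1)$.

By Theorem~\ref{signs} and \eqref{negligible}, the set $\cF_n(u)$ therefore has density $1/2$, and
$$\lim_n\ \Av_{\cF_n(u)}S_\la=M_0^S(x^\la).$$
This holds for $u=0$, and for $u=1$ under the assumption of (ii).

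Finally, $E_d$ has no rational $p$-torsion. So for $d\in\cF_n(u)$ we have $|\sel_{p^i}(E_d)|=p^{iu}|\Sha(E_d)[p^i]|$, that is,
$$S_\la(d)=p^{u|\la|}x^\la(\Sha(E_d)).$$
The average of $x^\la(\Sha(E_d))$ thus tends to $p^{-u|\la|}M_0^S(x^\la)$. By \eqref{poonen}, this is $M_u^S(x^\la)$. \qed

\subsection{Higher ranks and non-trivial groups}
In \cite{DJ}, the passage from Tate-Shafarevich groups to Selmer groups assumes that curves of rank at least $2$ do not contribute to the averages. In our families this is a theorem.

\begin{corollary}
Let $p$, $\la$, $q$ and $E$ be as in Theorem~\ref{main}. Then the sum of $S_\la(d)$ over the $d\in\cF_n$ with $\rk E_d(K)\geq2$ is $o(|\cF_n|)$. So is the sum of $p^{|\la|\rk E_d(K)}$ over these $d$.
\end{corollary}
\begin{proof}
Combine Theorem~\ref{corank} with \eqref{negligible}, and note that $p^{|\la|\rk E_d(K)}\leq S_\la(d)$.
\end{proof}

\begin{corollary}
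Let $p\geq5$, let $q$ be prime to $p$ and large in terms of $p$, and let $E$ satisfy {\rm(H)}. Over $\cF_n(0)$, the averages of $|\Sha(E_d)[p]|$ and of its square tend to $1+p$ and $(1+p)(1+p^2)$. The proportion of $d\in\cF_n(0)$ with $\Sha(E_d)[p]\neq0$ lies between
$$\frac{p}{p^2+p-1}-o(1)\qquad\text{and}\qquad\frac{p}{p^2-1}+o(1).$$
\end{corollary}
\begin{proof}
The averages are the cases $\la=1^1$ and $\la=1^2$ of Theorem~\ref{main}(i). So $|\Sha(E_d)[p]|-1$ has limiting mean $p$ and limiting mean square $p^3+p^2-p$. The lower bound follows from the Cauchy-Schwarz inequality. For the upper bound, a non-trivial $\Sha(E_d)[p]$ has at least $p^2$ elements, by the Cassels-Tate pairing.
\end{proof}

\noindent{\bf Remark.} The constant $C(p,\la)$ does not depend on $E$, but our proof does not bound it independently of $\la$. For a given $q$ we therefore obtain finitely many moments, and not the whole of Delaunay's distribution.

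\end{document}
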